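\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\bu}{{\bf u}}
\newcommand{\bq}{{\bf q}}
\newcommand{\Ra}{{\rm R}}
\newcommand{\fm}{{\sf m}}
\newcommand{\fd}{{\sf d}}
\newcommand{\fw}{{\sf w}}
\newcommand{\fl}{{\sf l}}
\newcommand{\fb}{{\sf b}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cD}{{\cal D}}

\begin{document}

\begin{center}
  \Large\bf Obtaining Arbitrarily Many Frequencies And Arbitrary
  Routes To Chaos In Rayleigh-B\'enard Convection
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{3ex}
\begin{center}
  \bf Abstract
\end{center}

Experiments and simulations have found convecting flows with up to five incommensurate frequencies, and have shown that the dynamics depends strongly on the shape of the cell. We prove that the three-dimensional Boussinesq equations, with uniform plate temperatures, no-slip walls, and vertical insulating sidewalls, place no limit on this complexity. For any Prandtl number and any smooth one-parameter family of flows on a compact manifold, there is a cell that reproduces the family, to any accuracy and on an attracting invariant manifold, as the Rayleigh number alone is increased. The cell is a network of narrow channels that fits inside any given box, and the Rayleigh numbers are arbitrarily close to its onset value. In particular, for every~$N$ a single cell has stable states with $1,2,\ldots,N$ incommensurate frequencies in succession, followed by a strange attractor.

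\vspace{1ex}

\section{Introduction}

An old question about driven dissipative media is how their time dependence becomes complicated as the driving is increased~\cite{Cross93}. Landau and Hopf~\cite{Landau44} proposed that a fluid acquires independent frequencies one at a time. Newhouse, Ruelle, and Takens~\cite{NRT78} showed that a motion with three or more frequencies can be made chaotic by an arbitrarily small perturbation, which suggested that such a sequence should end early. Neither argument determines what the equations of an actual fluid experiment allow.

Much of the evidence comes from Rayleigh-B\'enard convection. Walden et al~\cite{Walden84} measured nonchaotic states with four and five frequencies. Lai, Chiam, Cross, and Greenside~\cite{Lai00} obtained five frequencies by integrating the Boussinesq equations in a $9.5\times4.5\times1$ box with no-slip insulating sidewalls. They also found that slight changes in the length of a box switch the flow among steady, periodic, quasiperiodic, and chaotic states. Other simulations have found a four-torus in two-dimensional convection~\cite{Zienicke98} and a Landau-Hopf sequence in a model of five oscillators~\cite{Kuznetsov13}.

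The closest rigorous result is due to Vakulenko~\cite{Vakulenko19}. He showed that a modified two-dimensional Boussinesq system can approximate any one vector field in the $C^1$ norm. To do so he adjusts a distributed heat source, a spatially varying gravitational force, the thermal boundary conditions, and the viscosity. Such sources and forces are absent from a Rayleigh-B\'enard experiment. More recently, Cadiot~\cite{Cadiot26} gave a computer-assisted proof of chaos for the Navier-Stokes equations with a steady body force in a periodic domain. That chaotic set comes from a homoclinic orbit and is not shown to attract nearby states.

In this paper, we keep exactly the equations and boundary conditions of Ref.~\cite{Lai00}, fix the Prandtl number at any value, and choose only the horizontal shape of the cell. Theorem~\ref{thm-routes} shows that this freedom is enough to obtain any finite-dimensional dynamics. Besides removing all auxiliary forcing, the theorem goes beyond Ref.~\cite{Vakulenko19} in two ways: a whole bifurcation sequence is obtained in one cell by raising the Rayleigh number, and the approximation holds with any number of derivatives. Both features are used in Theorem~\ref{thm-landau}, which replaces five numerically observed frequencies by any number of rigorously incommensurate ones. Our cells are specially designed, and we prove nothing about an empty rectangular box.

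The strategy of realizing vector fields on a center manifold is due to Pol\'a\v cik~\cite{Polacik95}, and its combination with fast-slow quadratic systems follows Vakulenko~\cite{Vakulenko19}. The new difficulty is that convection linearized about conduction is self-adjoint in every cell. The shape therefore controls only a symmetric matrix of growth rates, which by itself cannot cause oscillation. We get the missing antisymmetric part from the nonlinearity, by detuning the roll wave numbers. In the following sections, we first derive amplitude equations for networks of narrow channels and then apply them to a honeycomb network.

\section{Reduction Of The 3D Boussinesq Equations}
\label{sec-reduction}

The fluid occupies a cell $D\times(0,1)$, where $D$ is a bounded planar domain. For Prandtl number~$\sigma$ and Rayleigh number~R, the velocity~$\bu$, temperature~$T$, and pressure~$p$ satisfy
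\begin{equation}
\begin{gathered}
 \partial_t\bu+\bu\cdot\nabla\bu=-\nabla p+\sigma\nabla^2\bu+\sigma\Ra\, T\hat z,
 \qquad \nabla\cdot\bu=0,\\
 \partial_tT+\bu\cdot\nabla T=\nabla^2T .
\end{gathered}
\label{eq-bouss}
\end{equation}
We impose $\bu=0$ on all walls, $T=1$ at $z=0$, $T=0$ at $z=1$, and $\partial_nT=0$ on the sidewalls. We write $T=1-z+\theta$ and denote by $\Ra_c(D)$ the value at which the conducting state loses stability. The phase space $\cV$ consists of the pairs $U=(\bu,\theta)$ in $H^1$ with $\nabla\cdot\bu=0$, $\bu=0$ on all walls, and $\theta=0$ on the plates. The reflection $z\to1-z$, $u_z\to-u_z$, $\theta\to-\theta$ is a symmetry, and we call $U$ odd if the reflection reverses its sign.

\subsection{Networks of Narrow Channels}

Let $G$ be a connected planar graph made of finitely many straight segments. On each segment, $x$ is arc length and $y$ is the transverse coordinate. The relative width of the channels is
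\[
 h(x)=1+\sum_v s_v\chi_v(x).
\]
Here each of the finitely many $\chi_v$ is smooth and supported inside one segment, and $s=(s_v)$ ranges over a closed ball on which $h\ge1/2$. The domain $D_\delta(s)$ is the union of the strips $|y|<\delta h(x)/2$, each prolonged by~$\delta$ at both ends. For small~$\delta$ it is a connected Lipschitz domain. The strips overlap only in junction regions of diameter $O(\delta)$ around the vertices.

Put $\Ra_\delta=48\pi^2/\delta^2$ and $\Ra=(1+\rho)\Ra_\delta$. Brackets $\langle\cdot,\cdot\rangle$ and norms $\|\cdot\|_p$ refer to the volume measure divided by~$\delta$, and $K$ denotes constants independent of $\delta$ and~$s$. Define
\begin{align*}
 \fm(U,\tilde U)&=\langle\theta,\tilde\theta\rangle+(\sigma\Ra_\delta)^{-1}\langle\bu,\tilde\bu\rangle,\\
 \fd(U,\tilde U)&=\langle\nabla\theta,\nabla\tilde\theta\rangle+\Ra_\delta^{-1}\langle\nabla\bu,\nabla\tilde\bu\rangle,\\
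 \fw(U,\tilde U)&=\langle\theta,\tilde u_z\rangle,\qquad
 \fl(U,\tilde U)=\fd(U,\tilde U)-\fw(U,\tilde U)-\fw(\tilde U,U),\\
 \fb(U,\tilde U,\hat U)&=\langle\bu\cdot\nabla\tilde\theta,\hat\theta\rangle
   +(\sigma\Ra_\delta)^{-1}\langle\bu\cdot\nabla\tilde\bu,\hat\bu\rangle .
\end{align*}
The form $\fl$ is symmetric, and $\fb$ is antisymmetric in its last two arguments. Eq.~(\ref{eq-bouss}) and its boundary conditions become
\begin{equation}
 \fm(\partial_tU,V)+\fl(U,V)+\fb(U,U,V)=\rho\,\fw(U,V)
 \qquad\mbox{for all }V\in\cV .
 \label{eq-weak}
\end{equation}

As $\delta\to0$ one expects Darcy convection~\cite{Lapwood48} on $G\times(0,1)$. Its phase space $\cV_0$ consists of pairs $(\bq,\theta)$. The temperature lies in $H^1(G\times(0,1))$, which includes continuity across the vertices, and vanishes at $z=0,1$. The flux $\bq=(q_x,q_z)$ lies in $L^2$ and satisfies $\int\bq\cdot\nabla\varphi=0$ for all $\varphi\in H^1(G\times(0,1))$. The limiting forms are
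\begin{gather*}
 \fm_0=\int h\theta\tilde\theta,\qquad
 \fd_0=\int\Big(h\nabla\theta\cdot\nabla\tilde\theta+\frac{\bq\cdot\tilde\bq}{4\pi^2h^3}\Big),\\
 \fw_0=\int\theta\tilde q_z,\qquad
 \fb_0=\int(\bq\cdot\nabla\tilde\theta)\,\hat\theta ,
\end{gather*}
and $\fl_0$ is built from $\fd_0$ and $\fw_0$ as before. We use $\fb_0$ only when $\hat\theta$ is bounded.

In the rest of this section we assume a spectral gap. For some $\mu_*>0$ and all~$s$, the problem $\fl_0(U,\cdot)=\mu\,\fm_0(U,\cdot)$ has $n$ eigenvalues in $(-\mu_*,\mu_*)$, with odd eigenfunctions, and all other eigenvalues exceed $2\mu_*$.

Whenever such a gap is present, for $\delta=0$ or $\delta>0$, let $\cZ$ be the span of these $n$ modes. Choose an $\fm$-orthonormal basis $\Phi_i$ of $\cZ$, and put $\Phi=\sum a_i\Phi_i$ for $a\in\mathbb R^n$. By parity, $\fb$ vanishes on $\cZ^3$. There is thus a unique $\Psi=\Psi(a)$ in the $\fm$-orthogonal complement $\cZ^\perp$ with
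\begin{equation}
 \fl(\Psi,V)=\fb(\Phi,V,\Phi)\qquad\mbox{for all }V .
 \label{eq-psi}
\end{equation}
The coefficients of the amplitude equation are
\begin{equation}
\begin{gathered}
 M_{ij}=-\fl(\Phi_j,\Phi_i),\qquad B_{ij}=\fw(\Phi_j,\Phi_i),\\
 C_i(a)=\fb(\Phi,\Psi,\Phi_i)+\fb(\Psi,\Phi,\Phi_i).
\end{gathered}
\label{eq-coeffs}
\end{equation}
The matrix $M$ is symmetric and $C$ is a homogeneous cubic. We indicate the value of~$\delta$ by a superscript, and we take the basis for $\delta=0$ continuous in~$s$. Thin-network limits are well known for the Neumann Laplacian~\cite{Kuchment01}. We need the following version, which includes the velocity and the nonlinear terms.

\begin{lemma}
\label{lem-thin}
For small $\delta$ the spectral gap persists, and the bases can be chosen so that $M^\delta,B^\delta,C^\delta$ are continuous in~$s$ and converge to $M^0,B^0,C^0$ uniformly in~$s$.
\end{lemma}

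\begin{proof}
{\em Uniform inequalities.} On $\cV$ we have
\begin{equation}
 \|\theta\|_6\le K\|\nabla\theta\|_2,\qquad
 \|\bu\|_2\le K\delta\|\nabla\bu\|_2,\qquad
 \|\bu\|_6\le K\delta^{1/3}\|\nabla\bu\|_2 .
 \label{eq-ineq}
\end{equation}
The first is Sobolev's inequality on each strip, in the stretched coordinate $Y=y/(\delta h)$. The second is Poincar\'e's inequality along horizontal lines in a fixed direction parallel to no segment, since these lines meet $D_\delta$ in intervals of length $O(\delta)$. The third is Sobolev's inequality in $\mathbb R^3$ in our normalization. It follows that $\fm\le K\fd$ and $\fl+K\fm\ge\fd/2$ as quadratic forms.

{\em Compactness.} Let $\delta\to0$ along a sequence for which $s$ also converges. Convergence along all such sequences gives uniformity in~$s$. Suppose that $\fd(U_\delta,U_\delta)$ is bounded. Along a subsequence, on each stretched strip, $\theta_\delta$ converges weakly in $H^1$ and strongly in $L^2$ to a function $\theta(x,z)$. Away from the vertices, $\bu_\delta$ and $\partial_Y\bu_\delta$ converge weakly in $L^2$, and the limit $\bu$ vanishes at $Y=\pm1/2$. Put $\bq=h\int(u_x,u_z)\,dY$.

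The pair $U=(\bq,\theta)$ lies in $\cV_0$. Indeed, at fixed~$z$, the averages of $\theta_\delta$ across the ends of two adjoining strips differ by at most $K(\int_{D_\delta}|\nabla\theta_\delta|^2dx\,dy)^{1/2}$. This follows from the trace and Poincar\'e inequalities on the rescaled junction. The bound is $O(\delta^{1/2})$ in $L^2(dz)$, so $\theta$ is continuous across vertices. Next, smooth functions $\varphi$ that do not depend on~$x$ near the vertices are dense in $H^1(G\times(0,1))$ and extend to the cell independently of~$y$. The identity $\langle\bu_\delta,\nabla\varphi\rangle=0$ then gives the constraint on~$\bq$.

In this situation we say that $U_\delta\to U$ weakly. The junctions have normalized volume $O(\delta)$, so by Eq.~(\ref{eq-ineq}) the forms $\fm$ and $\fw$ converge along weakly convergent sequences. A function $u(Y)$ vanishing at $Y=\pm1/2$ satisfies $\int u_Y^2\,dY\ge12(\int u\,dY)^2$, with equality only for a parabola. Hence
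\begin{equation}
 \liminf\fd(U_\delta,U_\delta)\ge\fd_0(U,U).
 \label{eq-liminf}
\end{equation}
We call the convergence strong if $\fd(U_\delta,U_\delta)\to\fd_0(U,U)$. Each term of $\fd$ is separately lower semicontinuous. Strong convergence therefore forces $\nabla\theta_\delta$ and $\bu_\delta$ to converge in $L^2$, with vanishing contributions from their $y$~components and from the junctions. Applying Eq.~(\ref{eq-liminf}) to $U_\delta+tV_\delta$ and letting $t\to0^\pm$ shows that $\fd(U_\delta,V_\delta)$ converges to $\fd_0(U,V)$ when one sequence converges strongly and the other weakly.

{\em Every element of $\cV_0$ is a strong limit.} It suffices to treat a set with dense span. For temperatures we use the extensions just described. For fluxes, expand $q_x$ in cosines and $q_z$ in sines of~$z$. This shows that the fields $\bq=(-F\psi',F'\psi)$ have dense span, where $F(x)$ is smooth on each segment, constant near its ends, and has zero net outflow at each vertex. Here either $\psi\in C_c^\infty(0,1)$, or $F'=0$ and $\psi'\in C_c^\infty(0,1)$. On the strips define the planar field
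\[
 {\bf v}=\frac{6F}{h}\Big(\frac14-Y^2\Big)(1,\ \delta h'Y),
 \qquad\mbox{so that}\qquad
 \nabla\cdot{\bf v}=\frac{6F'}{h}\Big(\frac14-Y^2\Big).
\]
Near a junction these are Poiseuille flows with zero total flux. Their stream functions thus extend to one function on the rescaled junction whose gradient vanishes on the walls. This extends $\bf v$ with zero divergence and with $|\nabla{\bf v}|\le K/\delta$. The field $\bu=(-\psi'{\bf v},\ \psi\,\nabla\cdot{\bf v})$ is divergence free and vanishes on all walls. It converges strongly to~$\bq$, because the junctions contribute $O(\delta)$ to $\fd$, and on the strips all terms other than $\partial_yu_x$ and $\partial_yu_z$ contribute $O(\delta^2)$.

{\em Linear terms.} In the min-max principle, the strong approximations bound each eigenvalue from above, and compactness with Eq.~(\ref{eq-liminf}) bounds it from below. So each eigenvalue converges. Weak limits of normalized eigenfunctions are normalized eigenfunctions. The convergence is strong because an eigenfunction satisfies $\fd=2\fw+\mu\fm$. Even eigenfunctions have even limits, so the lowest $n$ modes are odd for small~$\delta$. To fix the basis, extend the temperatures of the limiting basis to the strips, with zero velocity and with the value zero in the junctions. Then project onto~$\cZ$ and apply the Gram-Schmidt process. The resulting $\Phi_i$ converge strongly, so $M^\delta$ and $B^\delta$ converge.

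{\em Cubic terms.} The temperature of an eigenfunction satisfies $-\nabla^2\theta=u_z+\mu\theta$, and the right side is bounded in $L^2$. Testing with $(\theta-k)_+$ for $k\ge0$ gives $\|(\theta-k)_+\|_6\le K|\{\theta>k\}|^{1/3}$. Stampacchia's iteration~\cite{Stampacchia65}, applied to $\pm\theta$, then gives $\|\theta\|_\infty\le K$. The velocity of an eigenfunction obeys $\|\bu\|_6\le K\delta^{-2/3}$ and
\[
 \|\bu\|_3\le Kk+\|(|\bu|-k)_+\|_2^{1/2}\,\|\bu\|_6^{1/2}.
\]
By $L^2$ convergence, $\limsup_\delta\|(|\bu|-k)_+\|_2$ tends to zero as $k\to\infty$. Hence $\|\bu\|_3=o(\delta^{-1/3})$.

Now let $U_\delta\to U$ strongly and $V_\delta\to V$ weakly. We claim that
\begin{equation}
 \fb(U_\delta,V_\delta,\Phi_i)\to\fb_0(U,V,\Phi_i).
 \label{eq-blimit}
\end{equation}
In the thermal part, the product of $\bu_\delta$ with the bounded temperature of $\Phi_i$ converges in $L^2$, and it is paired with a weakly convergent gradient. By H\"older's inequality with exponents $6,2,3$, the inertial part is at most $K\delta^2\cdot\delta^{-2/3}\cdot\delta^{-1}\cdot o(\delta^{-1/3})=o(1)$. This proves the claim.

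The same estimates bound the right side of Eq.~(\ref{eq-psi}), and the gap gives $\fl\ge\fd/K$ on $\cZ^\perp$. So $\Psi$ is bounded, and by Eq.~(\ref{eq-blimit}) it converges weakly to the solution of the limiting equation. Taking $V=\Psi$ shows that it converges strongly. Eq.~(\ref{eq-blimit}) now applies to both terms of $C^\delta$.

{\em Continuity in $s$.} For fixed $\delta$, the map $(x,y)\to(x,hy)$ carries the domain with $h=1$ onto $D_\delta(s)$. Pull back $\theta$ by composition and $\bu$ by the Piola transformation, which preserves zero divergence. All the forms then act on one space and depend continuously on~$s$ in norm. The same is therefore true of $\cZ$, its basis, and the coefficients.
\end{proof}

\subsection{Amplitude Equations Near Onset}

A channel of finite width has small errors in its growth rates, and these would dominate the dynamics near onset. We cancel them exactly by adjusting~$s$, using the transversality argument that Colin de Verdi\`ere~\cite{CdV} developed for multiple eigenvalues.

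\begin{lemma}
\label{lem-amp}
Suppose that $M^0(s_0)=0$ at an interior point~$s_0$, and that the derivative of $M^0$ there is an isomorphism onto the symmetric matrices. Fix a symmetric matrix $\hat M$, an integer~$r$, and a bounded set of $(a,\nu)\in\mathbb R^n\times\mathbb R$. One can choose $\delta$, $s$, and an arbitrarily small $\varepsilon>0$ with the following property. For $\Ra=(1+\varepsilon^2\nu)\Ra_\delta$, Eq.~(\ref{eq-bouss}) in $D_\delta(s)\times(0,1)$ has a locally invariant, exponentially attracting manifold with coordinates~$a$. In the time $\varepsilon^2t$, its vector field is as close as desired, in $C^r$ with respect to $(a,\nu)$, to that of
\begin{equation}
 \dot a=\hat Ma+\nu Ba-C(a),\qquad B=B^0(s_0),\quad C=C^0(s_0).
 \label{eq-amp}
\end{equation}
Moreover $\Ra_c/\Ra_\delta=1+O(\varepsilon^2)$.
\end{lemma}

\begin{proof}
Take a ball around $s_0$ so small that $B^0$ and $C^0$ vary little on it and $M^0$ has degree $\pm1$. Fix $\delta$ so small that Lemma~\ref{lem-thin} gives the same for $B^\delta$, $C^\delta$, and $M^\delta$. For every small~$\varepsilon$, the equation $M^\delta(s)=\varepsilon^2\hat M$ then has a solution in the ball. Constants may now depend on~$\delta$, but they are uniform in~$s$.

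Write $U=\varepsilon(\Phi+W)$ with $W\in\cZ^\perp$. Eq.~(\ref{eq-weak}) becomes
\begin{align}
 \partial_ta_i&=\varepsilon^2(\hat Ma)_i+\varepsilon^2\nu\,\fw(\Phi+W,\Phi_i)
   -\varepsilon\,\fb(\Phi+W,\Phi+W,\Phi_i),\label{eq-a}\\
 \partial_tW+{\cal A}W&=\varepsilon^2\nu\,\fw(\Phi+W,\cdot)-\varepsilon\,\fb(\Phi+W,\Phi+W,\cdot),
 \label{eq-W}
\end{align}
to which we add $\partial_t\nu=0$. Here ${\cal A}\ge\mu_*$ is the self-adjoint operator of $\fl$ on $\cZ^\perp$. Let ${\cal H}^\alpha$ be its fractional power spaces. We have ${\cal H}^{1/2}\subset L^6$, and so ${\cal H}^{1/4}\subset L^3$ by interpolation. Thus $\fb$ defines a bounded bilinear map from $\cV\times\cV$ to ${\cal H}^{-1/4}$. We cut off the right sides smoothly outside a large ball, after which each of their derivatives is $O(\varepsilon)$.

We use the invariant manifold theorem in the following form~\cite{Henry81}. Suppose that ${\cal A}\ge\mu_*$ is self-adjoint and that the right sides, as maps on $\mathbb R^{n+1}\times{\cal H}^{1/2}$ with values in $\mathbb R^{n+1}\times{\cal H}^{-1/4}$, are $O(\varepsilon)$ in $C^{r+2}$. Then for small~$\varepsilon$ there is an invariant graph $W=W(a,\nu)$ of size $O(\varepsilon)$ in $C^{r+1}$, and every solution converges exponentially to a solution on the graph. The constants depend only on $\mu_*$, $r$, and the bounds assumed.

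On the graph, $\partial_tW=D_aW\,\partial_ta=O(\varepsilon^2)$ in $C^r$. Eqs.~(\ref{eq-W}) and~(\ref{eq-psi}) therefore give $W=\varepsilon\Psi(a)+O(\varepsilon^2)$. Substituting in Eq.~(\ref{eq-a}) gives
\[
 \partial_ta=\varepsilon^2\big[\hat Ma+\nu B^\delta a-C^\delta(a)+O(\varepsilon)\big]
\]
in $C^r$, as required. Finally, the usual variational principle for onset reads $(\Ra_\delta/\Ra_c)^{1/2}=\max 2\fw/\fd=1-\min\fl/\fd$. The last term is $O(\varepsilon^2)$, since the lowest eigenvalue of $\fl$ is $O(\varepsilon^2)$ and $\fm\le K\fd$.
\end{proof}

\section{Applications}

We now apply this reduction to one family of networks. First we compute its cubic term and show that the nongradient part can be controlled through the lengths of some dead-end channels. We then use this control to obtain arbitrary bifurcation sequences, and finally we return to the question of how many frequencies a convecting flow can have.

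\subsection{Nongradient Dynamics in a Honeycomb Cell}

For $h=1$ the limiting problem separates. Let $H=-d^2/dx^2$ on $G$, acting on continuous functions whose outgoing derivatives sum to zero at each vertex. The flux obeys Darcy's law $\bq=-\nabla p+4\pi^2\theta\hat z$. If $Hf=k^2f$, then $\theta=f\sin j\pi z$ is an eigenfunction with
\begin{equation}
\begin{gathered}
 \bq=\frac{4\pi^2}{k^2+j^2\pi^2}\,\big(j\pi f'\cos j\pi z,\ k^2f\sin j\pi z\big),\\
 \mu=k^2+j^2\pi^2-\frac{4\pi^2k^2}{k^2+j^2\pi^2}.
\end{gathered}
\label{eq-modes}
\end{equation}
Here $\mu\ge0$, with equality only for $j=1$ and $k=\pi$. For $j=1$ the mode is odd and $\mu=(k^2-\pi^2)^2/(k^2+\pi^2)$. We therefore need a planar graph on which $\pi^2$ is a highly degenerate eigenvalue of~$H$. Triangular lattice patches were used for a similar purpose in Ref.~\cite{CdV}.

Take vertices $v_{ij}$ for $1\le i\le j\le n$ and $c_{ij}$ for $1\le i<j\le n$. Join $c_{ij}$ to $v_{ij}$, $v_{i,j-1}$, and $v_{i+1,j}$ by edges of length $3/2$. This is a triangular piece of the honeycomb lattice, with the $v_{ii}$ along its base. To each $v=v_{ij}$ attach a dead-end edge, which we call a stub. It has length~$1$ if $i<j$ and a large integer length~$L$ if $i=j$. Each stub carries one bump function $\chi_v\ge0$ with short, nonempty support.

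The limiting problem depends on the lengths of the edges and is unaffected by bends. We can thus draw this graph in any given rectangle by shrinking it and restoring the lengths with zigzags, keeping the supports of the $\chi_v$ straight.

Let $Hf=\pi^2f$ and write $f_v=f(v)$. On a stub $f=f_v\cos\pi x$, whose derivative vanishes at~$v$. On a honeycomb edge $f=f(0)\cos\pi x-f(3/2)\sin\pi x$. The condition at a honeycomb vertex therefore says that the values of~$f$ at its honeycomb neighbors sum to zero. Imposing this at the $v_{ij}$, in order of decreasing $j-i$, gives $f(c_{ij})=0$. Imposing it at the $c_{ij}$ gives Pascal's rule up to sign, so that
\[
 f_{v_{ij}}=(-1)^{j-i}\sum_{l=i}^{j}\binom{j-i}{l-i}f_{v_{ll}} .
\]
The eigenspace has dimension~$n$, with the $f_{v_{ii}}$ as coordinates. The monomial $f_{v_{ii}}f_{v_{jj}}$ occurs in $f_{v_{i'j'}}^2$ exactly when $[i',j']\supset[i,j]$. By this triangularity,
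\begin{equation}
 \mbox{the squares $f_v^2$ are a basis of the quadratic forms on the eigenspace.}
 \label{eq-basis}
\end{equation}

\begin{lemma}
\label{lem-cubic}
For each symmetric $n\times n$ matrix $\kappa$, the lengths and widths of the stubs can be chosen as analytic functions of a small parameter~$\eta$ so that Lemma~\ref{lem-amp} applies, with
\begin{equation}
 B_\eta=2\pi^2I+O(\eta),\qquad
 C_\eta=\nabla P_\eta-\frac{\eta}{3}\,\kappa\nabla Q+O(\eta^2).
 \label{eq-cubic}
\end{equation}
Here $P_\eta$ and $Q$ are quartic forms, and all coefficients are analytic in~$\eta$. The forms $P_0$ and $Q$ do not depend on~$\kappa$. In suitable orthonormal coordinates, both equal $(\pi^4/2L)\sum a_i^4+O(L^{-2})$ as $L\to\infty$.
\end{lemma}

\begin{proof}
{\em Tuning the stubs.} Lengthen the stub at $v$ by $\eta\tau_v$. After stretching the stubs back to their original lengths and rescaling $q_z$ to preserve the constraint, the limiting forms are analytic in $(\eta,s)$ on a fixed space. The quadratic forms do not mix vertical harmonics. The temperatures in $\cZ$ have the form $f(x)\sin\pi z$, and that of $\Psi$ has the form $\theta_2(x)\sin2\pi z$. The form $\fb_0$ is bounded on these harmonics because $H^1(G)\subset L^\infty$. So the spectral gap holds for small $(\eta,s)$, and the coefficients~(\ref{eq-coeffs}) are analytic.

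We identify $a$ with the corresponding function~$f$. On the unperturbed graph, $f=f_v\cos\pi x$ on every edge leaving~$v$. On those edges
\[
 E(f,g):=f'g'+\pi^2fg=\pi^2f_vg_v .
\]
Stretching a stub by a relative amount~$t$ changes $\int(f'g'-\pi^2fg)$ by $-t\int E(f,g)$ to first order. The lengthening thus changes the form of~$H$ on the eigenspace by $-\pi^2\eta\sum\tau_vf_vg_v$. By~(\ref{eq-basis}), we can choose the $\tau_v$ so that
\[
 H=\pi^2\big(I+\eta\kappa+O(\eta^2)\big)\qquad\mbox{on }\cZ .
\]
Since $\mu$ is quadratic in $k^2-\pi^2$, we have $M^0=O(\eta^2)$ at $s=0$.

For an unperturbed mode, the $z$~integrals of $|\nabla\theta|^2$ and of $|\bq|^2/4\pi^2$ both equal $E(f,f)/2$. The weights $h$ and $h^{-3}$ in $\fd_0$ then show that $\partial M^0/\partial s_v$ is the quadratic form $\pi^2f_v^2\int\chi_v$. By~(\ref{eq-basis}), the derivative of $M^0$ in~$s$ is an isomorphism. The implicit function theorem gives a nondegenerate zero $s_0(\eta)=O(\eta^2)$, so Lemma~\ref{lem-amp} applies. To first order in~$\eta$, we may compute $B$ and $C$ at $s=0$.

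{\em The cubic term.} By Eq.~(\ref{eq-modes}), the mode $f\sin\pi z$ has flux
\[
 \bq[f]=\big(\pi(2f-\eta\kappa f)'\cos\pi z,\ \pi^2(2f+\eta\kappa f)\sin\pi z\big)+O(\eta^2),
\]
which gives the formula for $B_\eta$. It also gives $\bq[f]\cdot\nabla(g\sin\pi z)=S(f,g)\sin2\pi z$, where
\[
 S(f,g)=\pi E(f,g)+\frac{\pi\eta}{2}\big[\pi^2(\kappa f)g-(\kappa f)'g'\big]+O(\eta^2).
\]
Terms with a factor $\eta$ may be evaluated on the unperturbed graph. There a product of two eigenfunctions lies in the domain of~$H$, and $H(fg)=2(\pi^2fg-f'g')$. The antisymmetric part of $S$ is therefore
\[
 \frac{\pi\eta}{8}H\Xi+O(\eta^2),\qquad \Xi=(\kappa f)\,g-f\,(\kappa g).
\]

Let $p_2(x)\cos2\pi z$ be the pressure of $\Psi$. Eqs.~(\ref{eq-psi}) and~(\ref{eq-modes}), with $j=2$, give
\[
 \theta_2=-\cG(H)S(f,f),\qquad p_2=8\pi^3\cD(H)^{-1}S(f,f),
\]
where $\cD(\xi)=\xi^2+4\pi^2\xi+16\pi^4$ and $\cG(\xi)=(\xi+4\pi^2)/\cD(\xi)$. Let $\tilde\Phi$ be the mode belonging to~$g$, and abbreviate $E=E(f,f)$. Integrals below are over~$G$. By the antisymmetry of $\fb_0$,
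\[
 \fb_0(\Phi,\Psi,\tilde\Phi)=\frac12\int S(f,g)\,\cG(H)S(f,f).
\]
The symmetric part of $S(f,g)$ contributes the derivative in the direction~$g$ of $\frac18\int S(f,f)\,\cG(H)S(f,f)$. The antisymmetric part contributes
\[
 \frac{\pi^2\eta}{16}\int\Xi\,H\cG(H)E+O(\eta^2).
\]
For the other term of $C$, we antisymmetrize in $f$ and~$g$, which cancels the vertical advection. Using $\int_0^1\cos2\pi z\,\sin^2\pi z\,dz=-1/4$, we find
\begin{align*}
 \fb_0(\Psi,\Phi,\tilde\Phi)&=\frac18\int p_2'\,(gf'-fg')
 =\frac18\int p_2\,(gHf-fHg)\\
 &=\pi^6\eta\int\Xi\,\cD(H)^{-1}E+O(\eta^2).
\end{align*}
Since $\xi\cG(\xi)+16\pi^4/\cD(\xi)=1$, the two contributions containing $\Xi$ add up to the local expression
\begin{equation}
 \frac{\pi^2\eta}{16}\int E\,\Xi
 =\frac{\pi^4\eta}{32}\sum_v\Lambda_vf_v^2\big[(\kappa f)_vg_v-f_v(\kappa g)_v\big].
 \label{eq-local}
\end{equation}
Here $\Lambda_v$ is the total length of the edges at~$v$, and we used that $\cos^2\pi x$ has mean $1/2$ on each edge. Define $Q=(\pi^4/32)\sum\Lambda_vf_v^4$. The right side of Eq.~(\ref{eq-local}) is the derivative in the direction~$g$ of $(\pi^4\eta/96)\sum\Lambda_vf_v^3(\kappa f)_v$, minus $(\eta/3)\nabla Q\cdot\kappa g$. This proves Eq.~(\ref{eq-cubic}), with $P_0=(\pi^2/8)\int E\,\cG(H)E$.

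{\em Long stubs.} We have $|a|^2=\frac14\sum\Lambda_vf_v^2$. So there are orthonormal coordinates with $f_{v_{ii}}=2a_iL^{-1/2}+O(L^{-3/2})$, and the formula for~$Q$ follows. Next, $Q=(\pi^2/8)\cG(0)\int E^2$ and $|\cG(\xi)-\cG(0)|\le K\min(1,\xi)$. Write $E=E_1+E_2$, where $E_1$ equals $E$ on the long stubs, tapers linearly to zero over their first unit of length, and vanishes elsewhere. Then
\[
 |P_0-Q|\le K\int\big[(E_1')^2+E_2^2\big]=O(L^{-2})|a|^4 . \qedhere
\]
\end{proof}

When all the rolls have the critical wave number, $\eta=0$ and Eq.~(\ref{eq-amp}) is a gradient flow with no sustained time dependence. The oscillations constructed below all come from the detuning term in Eq.~(\ref{eq-cubic}).

\subsection{Arbitrary Routes to Chaos}

The simulations of Ref.~\cite{Lai00} showed that neighboring geometries can have quite different dynamics. Our main result is that geometry can select any dynamics, together with its dependence on the Rayleigh number.

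\begin{theorem}
\label{thm-routes}
Fix a Prandtl number $\sigma>0$ and a rectangle. Let $X_\lambda$, $0\le\lambda\le1$, be a smooth family of vector fields on a compact manifold $\cM$ without boundary, and let $r\ge1$ and $\zeta>0$. There are a connected Lipschitz domain $D$ inside the rectangle, numbers $\Ra_0<\Ra_1$ with $|\Ra_i/\Ra_c(D)-1|<\zeta$, and a $C^r$ family of embeddings $\iota_\lambda:\cM\to\cV$ with the following property. For $\Ra=\Ra_0+\lambda(\Ra_1-\Ra_0)$, the manifold $\iota_\lambda(\cM)$ is invariant under Eq.~(\ref{eq-bouss}) in $D\times(0,1)$ and exponentially attracts a neighborhood in~$\cV$. After one constant rescaling of time, the flow on it is generated by a field $\tilde X_\lambda$ with
\begin{equation}
 \|\tilde X-X\|_{C^r(\cM\times[0,1])}<\zeta .
 \label{eq-close}
\end{equation}
\end{theorem}

\begin{proof}
Extend $X_\lambda$ to a slightly larger interval of~$\lambda$. Call a compact invariant manifold normally attracting if its normal contraction rate exceeds $r+1$ times the modulus of every tangential rate. We say that a $\lambda$-dependent system of ordinary differential equations {\em carries}~$X$ if it has a $C^{r+1}$ family of normally attracting copies of~$\cM$ on which Eq.~(\ref{eq-close}) holds, up to a constant rescaling of time. We use two standard results~\cite{Fenichel}.
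\begin{itemize}
\item[(a)] A normally attracting manifold persists, and moves little in $C^{r+1}$, under perturbations that are small in $C^{r+1}$. This holds jointly with parameters. Carrying~$X$ is therefore an open condition.
\item[(b)] Consider a smooth system $\dot b=F_1(b,y,\eta)$, $\eta\dot y=F_2(b,y,\eta)$ whose fast equation has a branch $y(b)$ of linearly attracting equilibria at $\eta=0$. Over a compact set of~$b$, and for small $\eta>0$, it has a slow manifold attracting at a rate of order $1/\eta$. The field on that manifold tends to $F_1(b,y(b),0)$ in $C^{r+1}$. So if this limiting field carries~$X$, the full system does too.
\end{itemize}
We pass from $X$ to Eq.~(\ref{eq-amp}) through a chain of systems that carry~$X$. Each parameter is fixed before the next is chosen.

{\em A quadratic system.} Embed $\cM$ in some $\mathbb R^d$ and extend $X_\lambda$ to a ball, with strong linear contraction along the fibers of a tubular neighborhood. The extension carries~$X$. On a ball of points $(\xi,\lambda)\in\mathbb R^{d+1}$, the functions $\sqrt{1+\alpha\cdot(\xi,\lambda)}$ with small $\alpha$ have dense span in $C^{r+1}$. This is the usual argument for ridge functions~\cite{Pinkus99}. No Taylor coefficient of $\sqrt{1+t}$ vanishes, so differentiation in~$\alpha$ at $\alpha=0$ puts every monomial in the closed span. By~(a), some finite sum
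\[
 \dot\xi=\sum_je_j\sqrt{1+\alpha_j\cdot(\xi,\lambda)},\qquad e_j\in\mathbb R^d,
\]
carries~$X$. By~(b), for large~$k$ so does
\[
 \dot y_0=k(\lambda-y_0),\qquad
 \dot y_j=k\big(1+\alpha_j\cdot(\xi,y_0)-y_j^2\big),\qquad
 \dot\xi=\sum_{j\ge1}y_je_j .
\]

Call these variables $b_1,\ldots,b_{n-1}$, with $b_1=y_0$. This defines~$n$. The system has the form
\[
 \dot b_i=c_i+\beta_i\lambda+(Ab)_i-q_ib_i^2,
\]
with $q_i\ge0$, $q_1=0$, and $(\beta_i)=(k,0,\ldots,0)$. By~(a), we may first make $q_i$ positive for all $i\ge2$. We may then give $q_1$ a much smaller positive value and set $\beta_i=ki^2q_1/q_i$. The substitution $b_i\to(3i/q_i)b_i$ now shows that
\begin{equation}
 \dot b_i=c_i+i\beta\lambda+(Ab)_i-3i\,b_i^2,\qquad 1\le i\le n-1,
 \label{eq-net}
\end{equation}
carries~$X$, for $\beta=kq_1/3>0$ and for a new vector~$c$ and matrix~$A$.

{\em Matching the nonlinearity.} Rescale $a$ in Eq.~(\ref{eq-amp}) so that $C_\eta$, $P_\eta$, and $Q$ are multiplied by $L/2\pi^4$. Then $P_0$ and $Q$ tend to $\frac14\sum a_i^4$ as $L\to\infty$. Put $a^*=(1,2,\ldots,n-1,Z)$ and $\gamma=\nabla P_0(a^*)$, and let $\Pi$ be the orthogonal projection onto $\gamma^\perp$. Use $b_1,\ldots,b_{n-1}$ as coordinates on $\gamma^\perp$, and consider there the system
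\begin{equation}
 \dot b=c+\beta\lambda\,\Pi a^*+Ab-\tfrac12\,\Pi\,D^2C_0(a^*)[b,b],
 \qquad C_0=\nabla P_0 .
 \label{eq-slow}
\end{equation}
In the limit $L\to\infty$ we have $\gamma=(1,2^3,\ldots,(n-1)^3,Z^3)$. For $i<n$, the $i$th component of $\Pi a^*$ is then $i+O(Z^{-2})$, and that of the quadratic term is $-3ib_i^2+O(Z^{-6})|b|^2$. So Eq.~(\ref{eq-slow}) is arbitrarily close to Eq.~(\ref{eq-net}) if first $Z$ and then $L$ are large. Fix them so that Eq.~(\ref{eq-slow}) carries~$X$, so that $a^*\cdot\gamma>0$, and so that the Hessian $\Sigma=D^2Q(a^*)$ has distinct eigenvalues. The last condition can be met because $\Sigma$ tends to the diagonal matrix with entries $3(a_i^*)^2$.

{\em Matching the linear terms.} Extend $A$ to $\mathbb R^n$ by $A\gamma=0$. Since $\Sigma$ has distinct eigenvalues, we can solve
\begin{equation}
 \tfrac16(\kappa\Sigma-\Sigma\kappa)=\tfrac12(A-A^T)
 \label{eq-comm}
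\end{equation}
for a symmetric matrix~$\kappa$, entry by entry in an eigenbasis of~$\Sigma$. Use this $\kappa$ in Lemma~\ref{lem-cubic}. By Eqs.~(\ref{eq-cubic}) and~(\ref{eq-comm}), the matrices $-DC_\eta(a^*)$ and $\eta A$ have the same antisymmetric part up to $O(\eta^2)$.

Let $J_0=-2\gamma\gamma^T/(a^*\cdot\gamma)$, and let $M_1$ be the symmetric part of $DC_\eta(a^*)+J_0+\eta A$. Then
\[
 M_1-DC_\eta(a^*)=J_0+\eta A+O(\eta^2).
\]
Because $DC_\eta(a^*)a^*=3C_\eta(a^*)$ and $J_0a^*=-2\gamma$, it follows that $M_1a^*-C_\eta(a^*)=O(\eta)$. The map $e\mapsto(\gamma e^T+e\gamma^T)a^*$ is invertible, its eigenvalues being $a^*\cdot\gamma$ and $2a^*\cdot\gamma$. So there is a vector $e=O(\eta)$, analytic in~$\eta$, for which the symmetric matrix $\hat M=M_1+\gamma e^T+e\gamma^T$ satisfies
\[
 \hat Ma^*-C_\eta(a^*)=\eta^2c .
\]
Since $\Pi\gamma=0$, we also have $\hat M-DC_\eta(a^*)=J_0+\eta J_1+O(\eta^2)$ with $\Pi J_1\Pi=A$.

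In Eq.~(\ref{eq-amp}), put $\nu=\eta^2\beta\lambda/2\pi^2$ and $a=a^*+\eta\tilde b$. This gives
\[
 \dot{\tilde b}=J_0\tilde b+\eta\Big(c+\beta\lambda a^*+J_1\tilde b
   -\tfrac12D^2C_0(a^*)[\tilde b,\tilde b]\Big)+O(\eta^2).
\]
The matrix $J_0$ vanishes on $\gamma^\perp$ and is negative along~$\gamma$. The component of $\tilde b$ along $\gamma$ is thus a fast variable that relaxes to zero, and the limiting slow system is exactly Eq.~(\ref{eq-slow}). By~(b), Eq.~(\ref{eq-amp}) carries~$X$ for some small $\eta>0$.

{\em Returning to the fluid.} Draw the graph with these stub lengths inside the rectangle, and apply Lemma~\ref{lem-amp} with $r+1$ derivatives. By~(a), the exact vector field on the resulting manifold carries~$X$. Nearby solutions of Eq.~(\ref{eq-bouss}) track solutions on that manifold exponentially, so the copies of~$\cM$ attract in~$\cV$. The Rayleigh number $(1+\varepsilon^2\eta^2\beta\lambda/2\pi^2)\Ra_\delta$ increases linearly with~$\lambda$, and its ratio to $\Ra_c$ is $1+O(\varepsilon^2)$.
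\end{proof}

\subsection{Multi-Frequency Dynamics in a Fixed Cell}

A power spectrum of finite resolution, as in Refs.~\cite{Walden84,Lai00}, cannot establish that frequencies are incommensurate. Nor is it enough to approximate one quasiperiodic flow, since the approximation may be mode locked or chaotic~\cite{NRT78}. The smooth dependence on~R in Theorem~\ref{thm-routes} lets us confine these outcomes to a small fraction of the Rayleigh numbers.

\begin{theorem}
\label{thm-landau}
Fix $\sigma>0$, a rectangle, an integer $N\ge2$, and $0<\zeta<1$. There are a cell $D\times(0,1)$, with $D$ inside the rectangle, and consecutive intervals $I_0,I_1,\ldots,I_{N+1}$ of Rayleigh numbers, of equal length and with $|\Ra/\Ra_c(D)-1|<\zeta$ throughout. For all $\Ra\in I_j$ outside a set of measure at most $\zeta|I_j|$, Eq.~(\ref{eq-bouss}) has
\begin{itemize}
\item an attracting steady state, if $j=0$;
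\item an attracting $j$-torus on which the flow is quasiperiodic with $j$ rationally independent frequencies, if $1\le j\le N$;
\item a hyperbolic strange attractor, if $j=N+1$.
\end{itemize}
\end{theorem}

\begin{proof}
We apply Theorem~\ref{thm-routes} on the sphere $S^{2N}$, with $\lambda$ rescaled to run over $[0,N+2]$ and with $I_j$ corresponding to $[j,j+1]$. For $\lambda\le N+1$, let $X_\lambda$ be given on a large ball in a chart $\mathbb C^N$ by
\[
 \dot z_l=\big(\lambda-l+\sqrt{-1}\,\lambda^{l-1}-|z_l|^2\big)z_l,\qquad 1\le l\le N .
\]
For $\lambda\ge N+1+\zeta/2$, let $X_\lambda$ be a fixed field with a hyperbolic strange attractor, such as a suspended Plykin attractor~\cite{NRT78} with contraction in the remaining directions. Interpolate smoothly in between. Hyperbolic attractors persist under $C^1$-small perturbations~\cite{Katok95}, which settles the case $j=N+1$.

Now let $j\le N$ and restrict $\lambda$ to $[j+\zeta/4,\,j+1-\zeta/4]$. The torus on which $|z_l|^2=\lambda-l$ for $l\le j$ and $z_l=0$ for $l>j$ is normally attracting. It therefore persists for $\tilde X_\lambda$, which settles the cases $j=0$ and $j=1$. For $j\ge2$, the flow on the perturbed torus is
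\[
 \dot\phi=\omega(\lambda)+F(\phi,\lambda),\qquad
 \omega(\lambda)=(1,\lambda,\ldots,\lambda^{j-1}),
\]
where $F$ can be made as small as we wish with any given number of derivatives.

We finish by a standard argument for frequency curves~\cite{BHS96}. For $\gamma_0>0$, call $\Omega\in\mathbb R^j$ Diophantine if $|k\cdot\Omega|\ge\gamma_0|k|^{-j^2}$ for all nonzero $k\in\mathbb Z^j$. The KAM theorem for flows on a torus~\cite{BHS96} concerns families $\dot\phi=\omega+F(\phi,\omega)$, with $\omega$ in a neighborhood of a compact set. It states that there is an integer $r=r(j)$ such that, if $F$ is small enough in $C^r$, there is a map $\omega\mapsto\Omega(\omega)$ with two properties. The map tends to the identity in $C^j$ as $F\to0$. Whenever $\Omega(\omega)$ is Diophantine, the flow is differentiably conjugate to $\dot\phi=\Omega(\omega)$. We apply this by regarding $F$ as a function of $\omega$ through $\lambda=\omega_2$.

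The vectors $\omega,\partial_\lambda\omega,\ldots,\partial_\lambda^{j-1}\omega$ are linearly independent. So for each $k\ne0$ and each~$\lambda$, one of the derivatives of order $0,\ldots,j-1$ of the function $k\cdot\Omega(\omega(\lambda))/|k|$ exceeds a fixed positive constant in modulus. These functions are also uniformly bounded in $C^j$. By Pyartli's lemma~\cite{Pyartli69}, such a function has modulus less than~$t$ on a set of measure at most $Kt^{1/(j-1)}$. The values of $\lambda$ that fail the Diophantine condition thus have measure at most
\[
 K\gamma_0^{1/(j-1)}\sum_{k\ne0}|k|^{-(j^2+1)/(j-1)} .
\]
The sum converges because the exponent exceeds~$j$, and $K$ does not depend on~$\gamma_0$. We choose $\gamma_0$ so that this bound is below $\zeta/2$ for all $2\le j\le N$. We then choose $r$ and the tolerance in Theorem~\ref{thm-routes} so that the KAM theorem applies.
\end{proof}

On these tori the temperature field determines the amplitudes~$a$, because $W=O(\varepsilon)$ in $C^1$ and the temperatures of the $\Phi_i$ are linearly independent. All $j$ frequencies are therefore present in the temperature field itself.

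\section{Conclusions}

We have shown that the shape of the sidewalls is enough to give Rayleigh-B\'enard convection any prescribed finite-dimensional dynamics, to any accuracy. For example, take the fluid with $\sigma=3.5$ and the $9.5\times4.5\times1$ box of Ref.~\cite{Lai00}. After suitable vertical insulating inserts are placed in the box, the Boussinesq equations have stable states with any desired number of incommensurate frequencies. This occurs arbitrarily close to onset, even though the linear problem there is self-adjoint. The mechanism is explicit: the widths of the stubs set the symmetric part of the coupling between modes, and their lengths set the antisymmetric part through Eq.~(\ref{eq-comm}).

These are existence results. The cells are multiply connected, their channels are narrow so that $\Ra_c$ is large, and the attractors are only shown to attract locally. We have not estimated the widths of the Rayleigh number intervals or the tolerances on the geometry, which may be far too small for an experiment. It remains open whether the number of frequencies is unbounded for empty rectangular boxes, and our method does not address spiral defect chaos in wide cells.

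\end{document}
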